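\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spe}{sp}

\title[Algebraic cycles and $G$-functions]{Algebraic cycles and $G$-functions:\\ polynomial heights in the Hodge locus of a curve}
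\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective family over a curve defined over a number field. We show that a fibre carrying an exceptional primitive algebraic cycle of degree $\delta$, in any codimension, has logarithmic height at most a power of $\delta$. The bound does not involve the degree of the field of definition. No degeneration is assumed, and the period domain need not be Hermitian. The proof shows that the parallel transport of an algebraic class pairs integrally with the cycles of nearby fibres at every place, those of bad reduction included, and recovers these integers from \'etale cohomology. This gives a global quadratic relation between values of $G$-functions at every such fibre.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The isolated points of the Hodge locus}

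\subsubsection{Exceptional cycles}
Let $K\subset\CC$ be a number field and $C$ a smooth geometrically connected curve over $K$. Let $f\colon X\to C$ be a smooth projective morphism of pure relative dimension $n$, with a closed embedding $X\subset\PP^N\times C$. The fibres need not be connected. We fix an integer $k$ with $0\le k\le n$, and a logarithmic Weil height $h$ attached to an ample divisor on the completion of $C$.

For $s\in C(\Qb)$ and a cycle $Z=\sum n_iZ_i$ of dimension $k$ on $X_s$, with $n_i\in\Z$, put
\[
\|Z\|=\sum|n_i|\deg Z_i .
\]
Let $z\in H^{2j}(X_s,\Q)$ be its class, where $j=n-k$. Write $z=\sum L^az_a$ for the Lefschetz decomposition, and set
\[
z^\dagger=\sum(-1)^{j-a}L^{n-2j+a}z_a\in H^{2k}(X_s,\Q).
\]
The form $(z,z')\mapsto z\cdot z'^\dagger$ is the usual polarisation of $H^{2j}(X_s,\Q)$.

\begin{definition}
The cycle $Z$ is \emph{exceptional} if $z$ has infinite orbit under $\pi_1(C(\CC),s)$. It is \emph{admissible} if $z^\dagger$ is an algebraic class.
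\end{definition}

A cycle with primitive class is admissible. So are divisors and curves, by the Lefschetz $(1,1)$ theorem. All cycles are admissible when $X_s$ satisfies the standard conjecture of Lefschetz type. This holds for complete intersections, surfaces, abelian varieties and their products \cite{Kleiman}. In these cases one can pass to fibre powers of $X$, and so treat algebraic tensors as well.

For example, take a Lefschetz pencil of hypersurfaces of dimension $2k$ with infinite monodromy. Every cycle is admissible, and a cycle is exceptional exactly when its class is not proportional to that of a linear section.

\subsubsection{The height bound}

\begin{theorem}\label{T1}
There are constants $c$ and $\kappa$ such that
\[
h(s)\le c\,\|Z\|^{\kappa}
\]
for every $s\in C(\Qb)$ and every admissible exceptional cycle $Z$ of dimension $k$ on $X_s$. If $C$ is open in $\PP^1$, any $\kappa>6\,b_{2k}(X_s)$ is allowed.
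\end{theorem}

Let $\Sigma(\delta)$ be the set of $s\in C(\Qb)$ whose fibre carries such a cycle with $\|Z\|\le\delta$.

\begin{corollary}\label{C1}
There are constants $c'$ and $\kappa'$ such that $\Sigma(\delta)$ has at most $c'\delta^{\kappa'}$ elements for all $\delta\ge1$. If $C$ is open in $\mathbb A^1$, then $\Sigma(\delta)$ consists of roots of a non-zero polynomial in $\Z[x]$ whose degree and logarithmic height are at most $c'\delta^{\kappa'}$.
\end{corollary}

\subsubsection{Context}
The components of positive period dimension of the Hodge locus are described by the geometric Andr\'e--Oort theorem \cite{RU} and by the geometric Zilber--Pink theorem \cite{BKU}. On a curve the Hodge locus consists of points, and their study is an arithmetic problem in which upper bounds for heights play a central part. For Shimura varieties there has been rapid progress. The Zilber--Pink conjecture has been obtained for curves in $\mathcal A_2$ (see \cite{OAI1} and its companion papers) and in $Y(1)^3$ \cite{Papas}. A proof for mixed Shimura varieties has been announced in \cite{OAI2}, a text we know only through \cite{ADEF}.

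For a general family the special subvarieties of the period domain have no algebraic equations, so there is nothing to which an arithmetic B\'ezout theorem could be applied. One can eliminate the cycle from a Chow variety or a Hilbert scheme, as Lairez and Sert\"oz do for quartic surfaces \cite{LS}. The number of variables then grows with $\delta$, and the resulting bound for $h(s)$ is exponential in a power of $\delta$. Degrees of Hodge loci have been estimated by Urbanik \cite{UrbDeg}. The bounds for heights known to us which come from $G$-functions require a degeneration of the family \cite{Andre,DO,UrbG}, or concern particular families of abelian varieties \cite{Andre95,OAI1,Papas}. Theorem~\ref{T1} gives a bound of B\'ezout type in general.

\subsubsection{What is not proved}
We do not prove the finiteness predicted by the Zilber--Pink conjecture for variations of Hodge structure. Nor do we reach the bound logarithmic in $\delta$ which Habegger conjectured for modular curves \cite{Hab}. Theorem~\ref{T1} is too weak to give large Galois orbits. Remark~\ref{limit} explains why our construction costs a power of $\delta$.

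\subsection{$G$-functions and strategy}
Choose a point $s_0$, the \emph{centre}, and an algebraic class $\gamma$ of codimension $k$ on $X_{s_0}$. The horizontal section $\gamma(x)$ of the Gauss--Manin connection through $\gamma$ is a vector of $G$-functions. At each place $v$ at which $s$ is close to $s_0$, we can sum this series $v$-adically and form
\[
t_v=\int_Z\gamma(s).
\]
Bombieri's principle \cite{Bombieri} bounds $h(s)$ when values of $G$-functions satisfy one non-trivial relation at all these places. Two difficulties arise.
\begin{itemize}
\item At a place of good reduction, $t_v$ is an intersection number on the common special fibre. At a bad place there is no smooth special fibre, and such places may carry the whole height of $s$.
\item The number $t_v$ depends on $v$.
\end{itemize}
Centres at smooth special fibres go back to Andr\'e \cite{Andre95} and Beukers \cite{Beukers}. For isogenies of elliptic curves, the integrality of $t_v$ is proved in \cite[\S3]{Papas}, following work of Daw, Orr and Papas. In \cite{OAI1,Papas} the dependence on $v$ is removed by comparing a relation with its Frobenius conjugate, which uses particular features of the groups involved.

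The first difficulty is resolved by the following statement, whose precise form is Theorem~\ref{integral}.

\begin{theorem}\label{T2}
At every place $v$ at which $s$ is close to $s_0$, the number $t_v$ is a rational integer, and $|t_v|\le B\|Z\|$ with $B$ independent of $v$, $s$ and $Z$. For a prime $\ell$ invertible at $v$, parallel transport in \'etale cohomology computes $t_v$ modulo $\ell$.
\end{theorem}

For the second difficulty, take $\ell>2B\|Z\|$, so that $t_v$ is determined by its residue modulo $\ell$. Transport modulo $\ell$ takes place on a finite \'etale cover of $C$. It follows that there is a single \emph{algebraic} power series whose $v$-adic value at $s$ is $t_v$, for all the places $v\nmid\ell$ in question. Two primes $\ell$ suffice to cover all places, and we obtain a global relation of degree two. The differential system now depends on $Z$, so we need Bombieri's principle with a polynomial dependence on the rank.

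\subsection{Organisation of the text}
Section~\ref{s2} fixes notation and reduces the problem to an open subset of the line and to finitely many centres. Section~\ref{s3} proves the form of Bombieri's principle that we need. Section~\ref{s4} bounds the size of the connection attached to an \'etale cover. Section~\ref{s5} proves Theorem~\ref{T2}. Theorem~\ref{T1} and its corollary are deduced in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Reduction to the line}\label{line}
Removing finitely many points from $C$ does not affect our statements. Choose a non-constant function $x$ on $C$. After shrinking $C$, it is a finite \'etale map onto an open subset $U$ of $\mathbb A^1$. We replace $f$ by $x\circ f$. Embedding $C$ in $\PP^e\times U$ and applying a Segre map does not change degrees of cycles or admissibility. Exceptional cycles remain exceptional, and $h(s)$ is bounded linearly in terms of the height of $x(s)$. We may therefore assume that
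\[
C=\Spec K[x,1/q],\qquad q\in K[x]\text{ squarefree of degree }a\ge1,
\]
and that $h$ is the usual height. We put $r=b_{2k}(X_s)$.

\subsection{Choice of the centres}
We say that a class $\gamma\in H^{2k}(X_{s_0},\Q)$ \emph{detects} a cycle $Z$ on $X_s$ if the pairings of $Z$ with the transports of $\gamma$ along all paths from $s_0$ to $s$ take infinitely many values.

\begin{lemma}\label{centres}
There are finitely many algebraic classes, on fibres over points of $C(\Qb)$, such that every admissible exceptional cycle is detected by one of them.
\end{lemma}

\begin{proof}
We first show that $z^\dagger$ detects $Z$. Let $Q$ be the polarisation of $H=H^{2j}(X_s,\Q)$, and let $G$ be the identity component of the Zariski closure of the monodromy group. By \cite[4.1--4.2]{Deligne}, the $G$-module $H$ is semisimple and $H^G$ is a sub-Hodge structure. Let $z'$ be the projection of $z$ to the orthogonal complement $H'$ of $H^G$. It is a Hodge class, non-zero because $Z$ is exceptional. Hence $Q(z',z')>0$.

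Suppose that $Q(gz,z)$ takes finitely many values on the monodromy group. Then it is constant on $G$, so $z'$ is orthogonal to the submodule $M$ spanned by the vectors $gz'-z'$, $g\in G$. The image of $z'$ in $H'/M$ is invariant, and $H'$ is semisimple without invariants. Thus $z'\in M$ and $Q(z',z')=0$, a contradiction.

Now consider the local subsystem of $R^{2k}f_*\Q$ generated by all algebraic classes on all fibres over $C(\Qb)$. It is generated by finitely many of them. For $Z$ admissible, $z^\dagger$ is a finite linear combination of transports of these generators. Hence one of them detects $Z$.
\end{proof}

We treat these classes one at a time. After enlarging $K$ and translating $x$, the centre is the point $0$, and $q(0)\ne0$.

\subsection{Heights and sizes}
Absolute values $|\cdot|_v$ extend the usual ones on $\Q$. A sum $\sum_v$ over the places of a number field $K'$ is always taken with the weights $[K'_v:\Q_v]/[K':\Q]$. Thus $h(\xi)=\sum_v\log^+|\xi|_v$. For a polynomial, vector or matrix, $|\cdot|_v$ is the maximum over the coefficients. The \emph{size} of a finite family of series $y_i=\sum_jy_{ij}x^j\in K[[x]]$ is
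\[
\limsup_{\nu\to\infty}\frac1\nu\sum_v\log^+\max_{i,\;j\le\nu}|y_{ij}|_v .
\]

Let $E$ be a vector bundle with connection on $C$. Choose a basis, and a fundamental matrix $\Phi$ of horizontal sections over $K[[x]]$. The $K[x,1/q]$-module generated by the entries of $\Phi$ and $\Phi^{-1}$ does not depend on these choices. We write $\sigma(E)$ for the supremum of the sizes of its finite subsets. Then
\begin{equation}\label{sizes}
\sigma(E')\le\sigma(E),\qquad
\sigma(E_1\oplus E_2),\ \sigma(E_1\otimes E_2)\le\sigma(E_1)+\sigma(E_2),
\end{equation}
where $E'$ is a subconnection of $E$. The first inequality follows by taking $\Phi$ block triangular.

The size of $q^{-i}$ is the same for all $i\ge1$. So $\sigma(E)$ is finite when the entries of $\Phi^{\pm1}$ are $G$-functions. By \cite[Ch.~V, Appendix]{Andre} and Poincar\'e duality, this is the case for the Gauss--Manin connection
\[
V=R^{2k}f_*\Omega^\bullet_{X/C}.
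\]
This connection has regular singularities.

\section{Global relations in a general setting}\label{s3}

The following is a version of the theorem of Bombieri \cite{Bombieri} and Andr\'e \cite[Ch.~VII]{Andre}. The proof is their method, with the derived Pad\'e approximants of the Chudnovskys (see \cite[Ch.~VI]{Andre}). We give it because the bound must not involve the height of a connection matrix.

\begin{proposition}\label{hasse}
Let $E$ be a connection of rank $m$ on $C$ with regular singularities, and $y$ a horizontal section of $E$ over $K[[x]]$. For each place $v$ of $K$ let $0<\rho_v\le1$, with $\rho_v=1$ for almost all $v$. Suppose that $y$ converges, and that $q$ has no zero, in the disc $|x|_v<\rho_v$.

Let $K'/K$ be finite, let $\xi\in C(K')$ be non-zero, and let $\lambda$ be a linear form on $E_\xi$ defined over $K'$. Assume:
\begin{itemize}
\item[(i)] $\lambda(y(\xi))=0$ at every place $v$ of $K'$ with $|\xi|_v<\rho_v$;
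\item[(ii)] $\lambda$ is non-zero on the fibre of the smallest subconnection containing $y$.
\end{itemize}
Then, with $\rho=\sum_v\log(1/\rho_v)$ and a constant $c(q)$ depending only on $q$,
\[
h(\xi)\le c(q)\,m^3\,(1+\sigma(E)+\rho).
\]
\end{proposition}

\begin{proof}
By \eqref{sizes} we may assume that $E$ is the smallest subconnection containing $y$. Write $\sigma=\sigma(E)$. Call a place \emph{close} if $|\xi|_v<\rho_v$. There are finitely many close places, and
\begin{equation}\label{close}
\sum_{v\text{ close}}\log(\rho_v/|\xi|_v)\ge h(\xi)-\rho .
\end{equation}
At a close place $y(\xi)\ne0$, since a non-zero solution does not vanish at an ordinary point. If $m=1$ there is therefore no close place, and $h(\xi)\le\rho$. Assume $m\ge2$.

Let $\nu$ tend to infinity. The symbols $O(1)$ and $o(\nu)$ below may depend on all the other data. Put
\[
\varepsilon=\frac1{4am},\qquad T=\Big\lfloor\frac{(m-\varepsilon)\nu}{m-1}\Big\rfloor,
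\]
so that $\nu<T\le2\nu$ for large $\nu$. Extend $E$ to a bundle on $\PP^1$ on which the connection has logarithmic poles. Choose a basis of it over $\mathbb A^1$ in which $y_1(0)\neq0$. Let $D=\nabla_{d/dx}$.

\emph{Construction.} We look for a non-zero $P\in K[x]^m$ of degree at most $\nu$ such that
\[
y_1P_i-y_iP_1=O(x^T)\qquad(2\le i\le m).
\]
These are at most $(m-\varepsilon)\nu$ linear equations in more than $m\nu$ unknowns. Each has height at most $2\sigma\nu+o(\nu)$. Siegel's lemma over $K$ \cite[\S2.9]{BG} gives a solution with
\[
\sum_v\log|P|_v\le\frac m\varepsilon\,2\sigma\nu+o(\nu)=8am^2\sigma\nu+o(\nu).
\]
We have $P=uy+O(x^T)$ with $u=P_1/y_1$. Put $P^{[i]}=q^iD^iP/i!$. The operator $q^iD^i$ is a product of operators $qD-lq'$, and $x^iD^i$ is a product of operators $xD-l$. Since the poles are logarithmic, $P^{[i]}$ is therefore a vector of polynomials, and, uniformly in $i$,
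\begin{equation}\label{derived}
\deg P^{[i]}\le\nu+i(a-1)+O(1),\qquad
P^{[i]}=\frac{q^iu^{(i)}}{i!}\,y+O(x^{T-i}).
\end{equation}

\emph{Non-vanishing.} The $K(x)$-span of the $P^{[i]}$ is stable under $D$, and so defines a subconnection $E'$ of $E$. As $\ord_0P\le\nu<T$, we have $\ord_0u\le\nu$ and $P/u\equiv y\pmod x$. Hence $y(0)\in E'_0$. Thus $y$ is a section of $E'$, and $E'=E$. Consequently
\[
W=\det(P^{[0]},\dots,P^{[m-1]})\ne0 .
\]
By \eqref{derived}, $\deg W\le m\nu+O(1)$ and $\ord_0W\ge(m-1)(T-m)$. It follows that $\ord_\xi W\le\varepsilon\nu+O(1)$.

Extend $\lambda$ to a formal horizontal linear form at $\xi$, and let $i=\ord_\xi\lambda(P)$. Computing $W$ in a local dual basis whose first element is $\lambda$ gives $\ord_\xi W\ge i-m+1$. With $R=P^{[i]}$ we obtain
\[
i\le\varepsilon\nu+O(1),\qquad \theta:=\lambda(R(\xi))\ne0 .
\]

\emph{Estimates.} We have $\deg R\le2\nu$ and
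\[
R=q^i\,\Phi\,\frac1{i!}\Big(\frac d{dx}\Big)^i(\Phi^{-1}P).
\]
Only the coefficients of $\Phi$ up to order $2\nu$, and those of $\Phi^{-1}$ up to order $3\nu$, contribute. Hence, for a constant $c_1$ depending only on $q$,
\[
\sum_v\log|R|_v\le\big((8am^2+5)\sigma+c_1\big)\nu+o(\nu).
\]

At the places which are not close we use the trivial estimate for $\log|\theta|_v$, namely $\log|R|_v+\deg R\cdot\log^+|\xi|_v$, with a total error $o(\nu)$.

At a close place choose $l$ with $y_l(\xi)\ne0$. By (i),
\[
y_l(\xi)\,\theta=\sum_{l'}\lambda_{l'}\,(y_lR_{l'}-y_{l'}R_l)(\xi).
\]
The series on the right vanish to order at least $T-i$ at $0$. The Schwarz lemma, on discs with radius tending to $\rho_v$, gives
\[
\log|\theta|_v\le\log|R|_v-(T-i)\log(\rho_v/|\xi|_v)+o(\nu).
\]
The product formula and \eqref{close} now give
\[
(T-i-\deg R)\,h(\xi)\le\big(2\rho+(8am^2+5)\sigma+c_1\big)\nu+o(\nu).
\]
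Finally,
\[
T-i-\deg R\ge\Big(\frac{1-\varepsilon}{m-1}-a\varepsilon\Big)\nu-O(1)\ge\frac{\nu}{2m}-O(1).
\]
Divide by $\nu$ and let $\nu\to\infty$.
\end{proof}

\section{\'Etale covers of discs}\label{s4}

Statements of the following kind are due to Dwork and Robba \cite{DR}. A crude radius is enough for us, and it has a short proof.

\begin{lemma}\label{split}
A finite \'etale cover of degree $\Delta$ of the closed unit disc over $\CC_p$ splits over the disc $|x|<\Delta^{-2}$.
\end{lemma}

\begin{proof}
Let $A$ be the affinoid algebra of the cover, with its supremum norm. Its reduction is a reduced curve, finite over the affine line and of degree at most $\Delta$. Let $P$ be a point of the cover which reduces to a smooth point of this curve. Its formal fibre is an open unit disc \cite[Prop.~2.2]{BL}, with a coordinate $w$ vanishing at $P$. On this disc
\[
x-x(P)=\sum_{i\ge1}c_iw^i,\qquad |c_i|\le1 .
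\]
Moreover $|c_e|=1$, where $e\le\Delta$ is the ramification index of the reduced map at the reduction of $P$.

The derivative of this series has no zero in the open disc. Hence $|c_1|\ge|ec_e|\ge1/\Delta$. Substituting $w=c_1w'$ and $x-x(P)=c_1^2x'$ gives a series $x'=w'+\cdots$ with integral coefficients, whose inverse also has integral coefficients. So the cover has a section through $P$ over the disc $|x-x(P)|<\Delta^{-2}$. Cauchy's inequality gives
\[
\Big|\frac1{i!}\frac{d^ig}{dx^i}(P)\Big|\le\|g\|\,\Delta^{2i}\qquad(g\in A,\ i\ge0).
\]
Every element of $A$ attains its norm at such a point $P$, because the smooth points are dense in the reduction. The inequality therefore holds at all points of the cover. At the points above $0$ it shows that the formal sections converge for $|x|<\Delta^{-2}$.
\end{proof}

Let $\pi\colon C'\to C$ be a finite \'etale cover over $K$. The bundle $\pi_*\cO$ has a connection with regular singularities, whose horizontal sections are the locally constant functions on $C'$.

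\begin{lemma}\label{algsize}
Let $0<\rho_v\le1$, with $\rho_v=1$ for almost all $v$. Suppose that for each $v$ the disc $|x|_v<\rho_v$ lies in $C$ and that $\pi$ splits over it, after extension of scalars. Then $\sigma(\pi_*\cO)\le\sum_v\log(1/\rho_v)$.
\end{lemma}

\begin{proof}
The series in the definition of $\sigma(\pi_*\cO)$ are algebraic, and converge for $|x|_v<\rho_v$. By Eisenstein's theorem, any finite family of them is integral outside a finite set of places. Each place in this set contributes at most $\log(1/\rho_v)$ to the size.
\end{proof}

\section{Transport of algebraic classes}\label{s5}

\subsection{Statement}
Let $\gamma$ be an algebraic class of codimension $k$ on $X_0$. The Chow ring of $X_0$ is generated over $\Q$ by Chern classes of globally generated vector bundles. After replacing $\gamma$ by a multiple and enlarging $K$, we may therefore write
\[
\gamma=\varphi^*\vartheta,\qquad \varphi\colon X_0\to\GG,\qquad\vartheta\in\mathrm{CH}^k(\GG),
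\]
where $\GG$ is a product of Grassmannians. We regard $\GG$ and $\vartheta$ as defined over $\Z$, and give $\GG$ its Pl\"ucker--Segre embedding.

Let $\gamma(x)$ be the horizontal section of $V$ over $K[[x]]$ through the de Rham class of $\gamma$. A cycle $Z$ of dimension $k$ on $X_\xi$ defines a linear form $\int_Z$ on $V_\xi$. It is normalised so that the $k$-th power of the hyperplane class has integral $\deg Z$.

For a prime $\ell$, let $\cF_\ell=R^{2k}f_*\Z/\ell(k)$. Let $\pi_\ell\colon C_\ell\to C$ be the finite \'etale cover which represents the dual of $\cF_\ell$. The cycle $Z$ defines a point $[Z]_\ell$ of $C_\ell$ above $\xi$. A geometric point $w$ of $C_\ell$ above $0$ has a pairing $\langle w,\gamma\rangle\in\Z/\ell$.

\begin{theorem}\label{integral}
There are a constant $B$ and radii $0<\rho_v\le1$, equal to $1$ for almost all $v$, with the following properties. The disc $|x|_v<\rho_v$ lies in $C$, and $\gamma(x)$ converges on it. Let $\xi\in\overline K_v$ lie in this disc, let $Z$ be a cycle of dimension $k$ on $X_\xi$, and put $t=\int_Z\gamma(\xi)$.
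\begin{itemize}
\item[(i)] The number $t$ is a rational integer, of ordinary absolute value at most $B\|Z\|$.
\item[(ii)] Let $\ell$ be a prime with $v\nmid\ell$. Suppose that $\pi_\ell$ splits over a disc $|x|_v<\rho'\le\rho_v$ containing $\xi$. Let $w$ be the point above $0$ on the sheet through $[Z]_\ell$. Then $t\equiv\langle w,\gamma\rangle\pmod\ell$.
\end{itemize}
\end{theorem}

At a bad place, $\gamma$ will be carried by the map from a singular special fibre to $\GG$. The next two subsections prepare this.

\subsection{Traces on an arbitrary model}
Let $F$ be a finite extension of $\Q_p$, with ring of integers $\cO_F$ and residue field $\FF$. We use the following properties of rigid cohomology \cite{Ber1,Ber2}.
\begin{itemize}
\item For $Y$ closed in $\PP^M_\FF$, the space $H^*_\rig(Y/F)$ is the de Rham cohomology of the tube $]Y[$. It depends only on $Y_{\rm red}$, is functorial, and commutes with finite extensions of $F$.
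\item Let $\cZ$ be a flat projective $\cO_F$-scheme with smooth generic fibre. Restriction from the tube gives a functorial map
\[
\spe\colon H^*_\rig(\cZ_\FF/F)\to H^*_\dR(\cZ_F).
\]
It is an isomorphism, compatible with Chern classes, when $\cZ$ is smooth.
\item On smooth projective varieties, rigid cohomology is crystalline cohomology, with its traces and cycle classes.
\item For $Y$ integral and projective of dimension $k$, one defines $\Tr_Y$ on $H^{2k}_\rig(Y/F)$ by pulling back to a smooth alteration and dividing by its degree. Let now $Y$ be projective of dimension at most $k$, with geometrically irreducible components. Then the traces on its components of dimension $k$ form a basis of the dual of $H^{2k}_\rig(Y/F)$.
\end{itemize}

Let $\cZ$ be a reduced flat projective $\cO_F$-scheme of pure relative dimension $k$. Write $\sum m_i[Y_i]$ for the cycle of its special fibre. Choose a projective birational map $\cZ'\to\cZ$, with $\cZ'$ flat and $\cZ'_F$ smooth. For $\alpha\in H^{2k}_\rig(\cZ_\FF/F)$ put
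\[
I(\alpha)=\int_{\cZ'_F}\spe(\alpha|_{\cZ'_\FF}),\qquad
J(\alpha)=\sum m_i\Tr_{Y_i}(\alpha).
\]
The first does not depend on $\cZ'$, since the de Rham trace is a birational invariant.

\begin{lemma}\label{trace}
We have $I=J$.
\end{lemma}

\begin{proof}
Both forms are additive over the components of $\cZ$, and are compatible with finite extensions of $F$. Both are multiplied by $e$ under pullback by a projective, generically finite map of degree $e$ between integral flat schemes. For $J$ this holds because specialisation of cycles commutes with proper push-forward \cite[\S20.3]{Fulton}.

After extending $F$, a linear projection gives a finite map $\cZ\to\PP^k_{\cO_F}$. We may assume that $\cZ$ is integral. We may then replace it by the normalisation of $\PP^k_{\cO_F}$ in a Galois closure of its function field. Let $\Gamma$ be the Galois group, so that $\cZ/\Gamma=\PP^k_{\cO_F}$.

The group $\Gamma$ is transitive on each geometric fibre of this quotient map. It is therefore transitive on the geometric components of $\cZ_\FF$. Hence the $\Gamma$-invariant linear forms on $H^{2k}_\rig(\cZ_\FF/F)$ form a line. Both $I$ and $J$ lie on this line. On the $k$-th power of the hyperplane class of $\PP^k$, both take the value $\#\Gamma$.
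\end{proof}

\subsection{Models near the centre}
Let $v\mid p$ be a finite place of $K$, let $\cO_v$ be the ring of integers of $K_v$, and let $\Lambda=\cO_v[[u]]$.

\begin{lemma}\label{model}
There are an embedding $\iota\colon\PP^N_K\to\PP^M_K$, given by forms of a degree $b$ independent of $v$, and a non-zero $\varpi\in\cO_v$, equal to $1$ for almost all $v$, with the following properties. Let $\cX_0$ be the closure of $\iota(X_0)$ in $\PP^M_{\cO_v}$, and let $Y$ be its special fibre.
\begin{itemize}
\item[(a)] The map $\varphi$ extends to $\cX_0$, and $\cO(1)\otimes\varphi^*\cO(-1)$ is globally generated on $\cX_0$.
\item[(b)] The substitution $x=\varpi u$ defines a map $\Spec\Lambda[1/p]\to C$. Let $\cX\subset\PP^M_\Lambda$ be the closure of the pullback of $X$. The fibre of $\cX$ over the closed point of $\Spec\Lambda$ has the same support as $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
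For $b$ large, $\cO(b)\otimes\varphi^*\cO(-1)$ is generated on $X_0$ by sections $e_i$. Increasing $b$, the products of $e_i$ with the homogeneous coordinates of $\varphi$ are restrictions of forms $F_{il}$ of degree $b$. These forms have no common zero on $X_0$. By the Nullstellensatz there is $\eta\in K^\times$, equal to $1$ for almost all $v$, such that
\[
|\eta\,\mu(P)|_v\le\max_{i,l}|F_{il}(P)|_v
\]
for all $P\in X_0(\overline K_v)$ and all monomials $\mu$ of degree $b$. Let the coordinates of $\iota$ be the $F_{il}$ and the $\eta\mu$.

Each closed point of $Y$ is the reduction of a point of $X_0(\overline K_v)$, so some coordinate $F_{il}$ is non-zero there. The projections $(F_{il})_l$ are thus defined on open sets which cover $\cX_0$. They agree on the generic fibre, hence everywhere, and so extend $\varphi$. The sections $e_i$ are locally the quotients of the $F_{il}$ by a non-vanishing coordinate of $\varphi$. They therefore extend, and have no common zero. This proves (a).

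Choose forms $G_1,\dots,G_g$ over $\cO_v$ which define $\cX_0$. After raising them to a power, they are the values at $x=0$ of forms $\widetilde G_i$ over $K_v[x,1/q]$ vanishing on $\iota(X)$. For $\varpi$ small, $q(\varpi u)$ is a unit of $\Lambda[1/p]$ and the forms $\widetilde G_i(\varpi u)$ have coefficients in $\Lambda$. These forms vanish on $\cX$, so its closed fibre is supported in $Y$. The reverse inclusion holds because $\cX_0\subset\cX$.

For almost all $v$ we can use one embedding $\iota$ and one set of forms $G_i$, $\widetilde G_i$, defined over a ring of $S$-integers of $K$. Then $\varpi=1$ works.
\end{proof}

\subsection{Proof of Theorem \ref{integral}}
By linearity we may assume that $Z$ is an integral subvariety.

\subsubsection{Archimedean places}
Choose $\rho_v$ so that the closed disc of radius $\rho_v$ lies in $C$. The integral Betti class of $\gamma$ extends to the preimage of a slightly larger disc. Represent it there by a smooth closed form. Then $t$ is the integral of this form over $Z$, and is an integer. Over the closed disc the form is bounded with respect to the Fubini--Study metric. Wirtinger's theorem gives $|t|\le B\deg Z$. Assertion (ii) is the comparison between \'etale and Betti cohomology.

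\subsubsection{Finite places: de Rham cohomology}
Use Lemma~\ref{model}, and put $\rho_v=|\varpi|_v$. Let $\mathbb D$ be the disc $|x|_v<\rho_v$. By (b), $\iota$ maps $f^{-1}(\mathbb D)$ into the tube $]Y[$. Consider
\[
\alpha=(\varphi|_Y)^*\vartheta\in H^{2k}_\rig(Y/K_v)=H^{2k}_\dR(]Y[).
\]
Its pullback is a class in the de Rham cohomology of the total space $f^{-1}(\mathbb D)$. By the construction of the Gauss--Manin connection \cite{KO} and rigid GAGA, such a class defines a horizontal analytic section of $V$ on $\mathbb D$. Its value at $0$ is $\spe(\alpha)=\varphi^*\vartheta$, by functoriality for $\cX_0\to\GG$. This section is therefore $\gamma(x)$, which consequently converges on $\mathbb D$.

Let $F/K_v$ be a finite extension over which $\xi$ and $Z$ are defined. Let $\cZ$ be the closure of $\iota(Z)$ in $\PP^M_{\cO_F}$. The cycle $\overline Z$ of its special fibre is effective, supported in $Y$, and of degree $b^k\deg Z$. By Lemma~\ref{trace},
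\begin{equation}\label{tformula}
t=I(\alpha)=J(\alpha)=\deg(\vartheta\cdot\varphi_*\overline Z)\in\Z .
\end{equation}
By (a), the degree of $\varphi_*\overline Z$ is at most $b^k\deg Z$. An effective cycle on $\GG$ is equivalent to a non-negative combination of Schubert varieties $\Omega$, each of degree at least one. Hence
\[
|t|\le b^k\max_\Omega|\deg(\vartheta\cdot\Omega)|\,\deg Z .
\]
The constant does not depend on $v$. This proves (i).

\subsubsection{Finite places: \'etale cohomology}
Let $\ell\ne p$. By proper base change over the complete local ring $\Lambda$, the class $(\varphi|_Y)^*\vartheta\in H^{2k}(Y,\Z/\ell(k))$ extends uniquely to $\cX$. The extension defines a section $\beta$ of $\cF_\ell$ over $\Spec\Lambda[1/p]$. Its restriction to $\cX_0$ is $\varphi^*\vartheta$, again by proper base change. So $\beta(0)$ is the \'etale class of $\gamma$.

The substitution $u=\xi/\varpi$ gives a map $\cZ\to\cX$. The trace map of the flat morphism $\cZ\to\Spec\cO_F$ commutes with base change \cite[XVIII, 2.9]{SGA4}. We evaluate it on the pullback of our class, over the generic and the special point. With \eqref{tformula} this gives
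\[
\langle[Z]_\ell,\beta(\xi)\rangle=t\bmod\ell .
\]
Pairing with $\beta$ is a locally constant function on the scheme $C_\ell\times_C\Spec\Lambda[1/p]$. A sheet over the disc $|x|_v<\rho'$ is a point of this scheme with values in the ring of analytic functions on that disc, which is a domain. The function is therefore constant on the sheet. This proves (ii).\qed

\section{Application: heights in the Hodge locus}\label{s6}

\subsection{Proof of Theorem \ref{T1}}
By \S\ref{line} and Lemma~\ref{centres}, it suffices to treat the cycles $Z$ detected by one class $\gamma$ on $X_0$, as in Section~\ref{s5}. Let $Z$ lie on $X_\xi$ with $\xi\ne0$, and put $\delta=\|Z\|$. Implied constants are now independent of $\xi$ and $Z$.

\subsubsection{The differential system}
Choose primes $\ell_1<\ell_2$ with $2B\delta<\ell_i\ll\delta$, which are odd and do not divide the order of the torsion in the integral cohomology of the fibres. The cover $\pi_{\ell_i}$ has degree $\ell_i^r$.

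Let $\tau_i$ be the function on the geometric fibre of $C_{\ell_i}$ above $0$ defined by
\[
\tau_i(w)\in\Z,\qquad|\tau_i(w)|<\ell_i/2,\qquad\tau_i(w)\equiv\langle w,\gamma\rangle\pmod{\ell_i}.
\]
It is Galois invariant, so it belongs to the fibre of $\pi_{\ell_i*}\cO$ at $0$. Let $\tau_i(x)$ be the horizontal section through it. Put
\[
E_i=V\oplus\pi_{\ell_i*}\cO,\qquad y_i=(\gamma(x),\tau_i(x)),\qquad
\lambda_i(\omega,g)=\int_Z\omega-g([Z]_{\ell_i}).
\]
We shall apply Proposition~\ref{hasse} to
\[
E=E_1\otimes E_2,\qquad y=y_1\otimes y_2,\qquad\lambda=\lambda_1\otimes\lambda_2 .
\]
The connection $E$ has regular singularities and rank $m\ll\delta^{2r}$.

\subsubsection{Radii and size}
Fix a finite set $S$ of finite places, independent of $Z$, such that for finite $v\notin S$ we have $\rho_v=1$ and $f$ has a smooth projective model over $\cO_v[[x]]$. With $\Delta=\ell_2^r$, put
\[
\rho'_v=\begin{cases}\rho_v\Delta^{-2}&\text{if }v\in S\text{ or }v\mid\ell_1\ell_2,\\ \rho_v&\text{otherwise.}\end{cases}
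\]
Both covers split over the disc $|x|_v<\rho'_v$, for every $v$. In the first case this follows from Lemma~\ref{split}, applied to closed discs with radius tending to $\rho_v$. At archimedean places the disc is simply connected. At the other places, smooth proper base change extends the covers to finite \'etale covers of $\Spec\cO_v[[x]]$, and these split after an unramified extension of $\cO_v$.

Each rational prime has total weight one. Hence Lemma~\ref{algsize} and \eqref{sizes} give
\[
\sum_v\log(1/\rho'_v)\ll\log(2\delta),\qquad\sigma(E)\ll\log(2\delta).
\]

\subsubsection{The relation is global}
Let $K'$ be a number field over which $\xi$ and $Z$ are defined, and let $v$ be a place of $K'$ with $|\xi|_v<\rho'_v$. Choose $i$ with $v\nmid\ell_i$, and let $t$ and $w$ be as in Theorem~\ref{integral}. The section $\tau_i(x)$ is constant on sheets, so
\[
\lambda_i(y_i(\xi))=t-\tau_i(w).
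\]
The two integers on the right are congruent modulo $\ell_i$, and both have absolute value less than $\ell_i/2$. They are equal. Hence $\lambda(y(\xi))=0$, which is hypothesis (i).

\subsubsection{The relation is not trivial}
Continue $y$ analytically along a path from $0$ to $\xi$ in $C(\CC)$. The vector obtained lies in the fibre of every subconnection containing $y$. The value of $\lambda$ on it is $(t-a_1)(t-a_2)$. Here $t\in\Z$ is the pairing of $Z$ with the transport of $\gamma$, and $a_i$ is a value of $\tau_i$. Since $\gamma$ detects $Z$, some path gives $|t|>\ell_2$. For this path the value is non-zero, which is hypothesis (ii).

Proposition~\ref{hasse} now gives
\[
h(\xi)\ll m^3\log(2\delta)\ll\delta^{6r}\log(2\delta).
\]
This proves Theorem~\ref{T1}.\qed

\begin{remark}\label{limit}
One might hope to replace $\ell_i$ by several small moduli. Suppose that $\tau$ is a sum of periodic functions on $\Z$ whose periods add up to $R$. The sequence $t-\tau(t)$ is non-zero and satisfies a reversible linear recurrence of order at most $R+2$. It cannot vanish at $R+2$ consecutive integers. A relation $t=\tau(t)$ valid for all $|t|\le B\delta$ therefore requires $R\ge2B\delta-2$.
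\end{remark}

\subsection{Proof of Corollary \ref{C1}}
We keep the reduction of \S\ref{line}. The height bound keeps most conjugates away from the singular fibres, and we then count lattice points.

\subsubsection{The Hodge norm of a cycle}
We claim that $z\cdot z^\dagger\ll\|Z\|^2$ for cycles on all fibres. The polarisation is flat, so it defines a monodromy invariant class in $H^{4k}(X_s\times X_s,\Q)$. By \cite[4.1.1]{Deligne} this is the restriction of a class $\eta$ on a smooth projective compactification of $X\times_CX$. Let $A$ be an ample class on this compactification. Wirtinger's theorem gives
\[
\Big|\int_{Z_i\times Z_{i'}}\eta\Big|\ll\deg_A(Z_i\times Z_{i'}).
\]
Let $H$ be the sum of the two hyperplane classes. For a fixed large $e$, the class $eH-A$ is relatively ample over $C$. Hence the right side is $\ll\deg Z_i\deg Z_{i'}$, which proves the claim.

\subsubsection{Counting}
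Cover $C(\CC)$ by finitely many relatively compact discs and finitely many sectors at the punctures. On each piece choose a flat integral basis of $R^{2j}f_*\Z$ modulo torsion. In this basis the Hodge filtration is definable in $\mathbb R_{\rm an,exp}$ \cite{BKT}. Put
\[
\mu(\xi)=1+\log^+|\xi|+\log^+|1/q(\xi)| .
\]
By Schmid's norm estimates \cite{Schmid} and the claim, there is an exponent $e'$ such that the class of a cycle $Z$ on $X_\xi$ has coordinates $\ll\|Z\|\,\mu(\xi)^{e'}$.

Let $z$ be a flat integral vector on one of the pieces, with infinite monodromy orbit. The set where $z$ is a Hodge class is discrete. Otherwise all its transports would be Hodge classes of the same norm, and would be finite in number. By o-minimality this set is finite, of cardinality bounded independently of $z$. Hence, for $U\ge1$, there are $\ll(\delta U^{e'})^r$ points $\xi$ with $\mu(\xi)\le U$ whose fibre carries an exceptional cycle with $\|Z\|\le\delta$.

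Let $\xi\in\Sigma(\delta)$. Each conjugate of $\xi$ over $K$ carries such a cycle, because being exceptional can be read on the geometric $\ell$-adic monodromy. The average of $\mu$ over these conjugates is $\ll1+h(\xi)\ll\delta^\kappa$. So at least half of them satisfy $\mu\ll\delta^\kappa$. Summing over Galois orbits gives
\[
\#\Sigma(\delta)\ll\delta^{r(1+\kappa e')},
\]
and the same bound holds for the set of all conjugates of points of $\Sigma(\delta)$. If $C$ is open in $\mathbb A^1$, take the product of their distinct minimal polynomials over $\Z$. By Theorem~\ref{T1} it has the required degree and height.\qed

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{Andre95} Y.~Andr\'e, Th\'eorie des motifs et interpr\'etation g\'eom\'etrique des valeurs $p$-adiques de $G$-fonctions, in \emph{Number theory (Paris, 1992--1993)}, Cambridge Univ. Press, 1995.

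\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA~4), tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{ADEF} V.~Aslanyan, G.~A.~Dill, S.~Eterovi\'c, G.~Fowler, Generic Zilber--Pink for Shimura varieties, arXiv:2612.22702.

\bibitem{BKT} B.~Bakker, B.~Klingler, J.~Tsimerman, Tame topology of arithmetic quotients and algebraicity of Hodge loci, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{BKU} G.~Baldi, B.~Klingler, E.~Ullmo, On the distribution of the Hodge locus, \emph{Invent. Math.} 235 (2024).

\bibitem{Ber1} P.~Berthelot, Finitude et puret\'e cohomologique en cohomologie rigide, \emph{Invent. Math.} 128 (1997).

\bibitem{Ber2} P.~Berthelot, Dualit\'e de Poincar\'e et formule de K\"unneth en cohomologie rigide, \emph{C. R. Acad. Sci. Paris} 325 (1997).

\bibitem{Beukers} F.~Beukers, Algebraic values of $G$-functions, \emph{J. Reine Angew. Math.} 434 (1993).

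\bibitem{Bombieri} E.~Bombieri, On $G$-functions, in \emph{Recent progress in analytic number theory}, vol.~2, Academic Press, 1981.

\bibitem{BG} E.~Bombieri, W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem{BL} S.~Bosch, W.~L\"utkebohmert, Stable reduction and uniformization of abelian varieties~I, \emph{Math. Ann.} 270 (1985).

\bibitem{DO} C.~Daw, M.~Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, \emph{Duke Math. J.} 174 (2025).

\bibitem{Deligne} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{DR} B.~Dwork, P.~Robba, On natural radii of $p$-adic convergence, \emph{Trans. Amer. Math. Soc.} 256 (1979).

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Hab} P.~Habegger, Weakly bounded height on modular curves, \emph{Acta Math. Vietnam.} 35 (2010).

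\bibitem{KO} N.~Katz, T.~Oda, On the differentiation of de Rham cohomology classes with respect to parameters, \emph{J. Math. Kyoto Univ.} 8 (1968).

\bibitem{Kleiman} S.~Kleiman, Algebraic cycles and the Weil conjectures, in \emph{Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland, 1968.

\bibitem{LS} P.~Lairez, E.~C.~Sert\"oz, Separation of periods of quartic surfaces, \emph{Algebra Number Theory} 17 (2023).

\bibitem{OAI1} OpenAI, Quaternionic division points on curves in the Siegel threefold, preprint, September 2026.

\bibitem{OAI2} OpenAI, Effective Zilber--Pink for mixed Shimura varieties, preprint, December 2026.

\bibitem{Papas} G.~Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem{RU} R.~Richard, E.~Ullmo, \'Equidistribution de sous-vari\'et\'es faiblement sp\'eciales et o-minimalit\'e: Andr\'e--Oort g\'eom\'etrique, with an appendix with J.~Chen, arXiv preprint, 2021.

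\bibitem{Schmid} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973).

\bibitem{UrbG} D.~Urbanik, Geometric $G$-functions and atypicality, \emph{Duke Math. J.} 174 (2025).

\bibitem{UrbDeg} D.~Urbanik, Degrees of Hodge loci, arXiv preprint, 2024.

\end{thebibliography}
\end{document}
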